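\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newcommand{\RR}{\mathbb R}
\newcommand{\pat}{\partial_t}
\newcommand{\pax}{\partial_x}
\newcommand{\one}{\mathbf 1}
\newcommand{\PV}{\mathrm{P.V.}}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}

\title{On the Muskat contour equation with arbitrary slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the scalar contour equation for a graph separating two fluids of equal viscosity in a two-dimensional porous medium, with the denser fluid below. For every bounded initial graph we prove that the vanishing viscosity approximations are strongly compact. This gives global weak solutions of the contour equation with no condition on the slope, in the plane and in a strip. In the plane we also prove weak-strong uniqueness and an eventual Lipschitz bound.
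\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two immiscible fluids filling a porous medium are separated by a free boundary, whose motion matters in hydrology and in oil recovery (see \cite{bear,muskat}). If the fluids have the same viscosity, then in suitable units the velocity $u$, the pressure $p$ and the density $\rho$ satisfy Darcy's law
\begin{equation}\label{darcy}
u=-\nabla p-(0,\rho),\qquad \nabla\cdot u=0,
\end{equation}
and the flow transports the density. In the stable Muskat problem
\begin{equation}\label{density}
\rho=\rho^2\one_{\{y<f(x,t)\}}+\rho^1\one_{\{y>f(x,t)\}},\qquad \rho^2>\rho^1.
\end{equation}
We normalize $\rho^2-\rho^1=2$.

When the depth is infinite, the graph solves the \emph{contour equation} (see \cite{cg,ccgs})
\begin{equation}\label{deep}
\pat f=\frac1\pi\,\pax\,\PV\int_\RR\arctan\left(\frac{f(x)-f(x-h)}{h}\right)dh.
\end{equation}
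This is a nonlocal scalar conservation law, and it has a meaning for every bounded $f$. Constantin, C\'ordoba, Gancedo and Strain \cite{ccgs} introduced its weak solutions and constructed them globally when $\|f_0'\|_{L^\infty}<1$. They also found an energy balance valid for all data, and they pointed out that it gives no compactness. Deng, Lei and Lin \cite{dll} obtained global weak solutions for monotone data. Cameron \cite{cam} obtained global classical solutions when $(\sup f_0')(\sup(-f_0'))<1$. Large slopes are also allowed if the $\dot H^{3/2}$ seminorm is small (see \cite{cl,an}). For recent local results and further references see \cite{cchnx,amw}. Each of these global results propagates a scale-invariant bound on $\pax f$. For general data this fails, since the slope of a smooth solution can blow up \cite{ccfgl}.

Between impervious walls at $y=\pm\pi/2$ the contour equation becomes (see \cite{cgo})
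\begin{multline}\label{confined}
\pat f=\frac1{2\pi}\PV\int_\RR\bigg[\frac{(\pax f(x)-\pax f(x-h))\sinh h}{\cosh h-\cos(f(x)-f(x-h))}\\
+\frac{(\pax f(x)+\pax f(x-h))\sinh h}{\cosh h+\cos(f(x)+f(x-h))}\bigg]dh.
\end{multline}
Here global weak solutions were constructed in \cite{g} under restrictions on both the slope and the amplitude. In the \emph{large amplitude regime} the interface touches a wall. For such data Zlato\v{s} proved local well-posedness \cite{z1} and, on the half-plane, finite time blow up \cite{z2}.

To our knowledge it has remained open whether \eqref{deep} or \eqref{confined} has a global weak solution for general data, even for data in $C_c^\infty$. We prove that both do, for every bounded initial graph. This question differs from that of solving \eqref{darcy} and the transport equation weakly in the bulk. Convex integration produces many bulk solutions (see \cite{cfg,sz,ccf}), but they mix the fluids and provide no graph solving a contour equation.

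Our starting point is an idea of Granero-Belinch\'on, Navarro and Ortega \cite{gno}. For a model of \eqref{deep} they obtained global weak solutions of arbitrary size by adding an artificial viscosity and using an entropy balance whose nonlocal term has a sign after symmetrization. We apply this scheme to the full equation, that is, to
\begin{equation}\label{viscous}
\pat f=N[f]+\epsilon\pax^2f,
\end{equation}
where $N[f]$ is the right-hand side of \eqref{deep} or \eqref{confined}. Our entropies are functions of the height instead of the slope. The nonlocal term again has a sign (see \eqref{symm} and \eqref{sign}), but the half derivative gained in \cite{gno} is not available.

The usual substitutes do not apply either. The flux need not be Lipschitz in $x$ or in the height, which excludes the arguments of Kruzhkov and DiPerna \cite{kr,dp}. It is also not known to be genuinely nonlinear, as is commonly assumed for rough fluxes (see, for instance, \cite{bgs}). So we allow the approximations to oscillate, and we study the length $\ell(x,t)$ of the vertical segment on which they do. Tartar's method shows that the horizontal velocity is a constant $c(x,t)$ on this segment. From this we deduce
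\begin{equation}\label{key}
\pat\ell+\pax(c\ell)\le0.
\end{equation}
Thus the area of the mixing zone cannot grow, and it is zero initially.

\subsection{Notation and functional framework}
We write $\Delta_hf(x)=(f(x)-f(x-h))/h$ and $\hat\chi(\xi)=\int e^{-i\xi y}\chi(y)dy$. The Hilbert transform is $\mathcal H$. We fix $\chi\in C_c^\infty(0,1)$ with integral one, and for an interval $I=(a,a+\delta)$ we set $\chi_I(y)=\delta^{-1}\chi((y-a)/\delta)$.

The stream function of $f\in L^\infty(\RR)$ and the flux are
\begin{equation}\label{psi}
\begin{gathered}
\psi_f(x,y)=\frac1\pi\int_\RR\left[\arctan\frac{y-f(z)}{x-z}+\frac{y-f(z)}{z}\one_{\{|z|>1\}}\right]dz,\\
\Psi[f](x)=\psi_f(x,f(x)).
\end{gathered}
\end{equation}
The second term in the bracket makes the integral absolutely convergent. If also $f\in L^2$, then $\Psi[f]$ differs by a constant from
$$
\bar\Psi[f]=\frac1\pi\PV\int_\RR\arctan(\Delta_hf)\,dh.
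$$
Thus $N[f]=\pax\Psi[f]$, and the next definition is that of \cite{ccgs}.

\begin{defi}\label{def}
A function $f\in L^\infty(\RR\times(0,\infty))$ is a global weak solution with datum $f_0$ if, for every $\varphi\in C_c^\infty(\RR\times[0,\infty))$,
$$
\int_0^\infty\!\!\int_\RR\big(f\,\pat\varphi-\Psi[f]\,\pax\varphi\big)dx\,dt+\int_\RR f_0\,\varphi(\cdot,0)\,dx=0.
$$
\end{defi}
We always take the representative that is weakly-$*$ continuous in time. The energy balance of \cite[Section 2]{ccgs} states that, for $f\in H^3(\RR)$,
\begin{equation}\label{D}
-\int_\RR fN[f]\,dx=D(f):=\frac1{2\pi}\iint_{\RR^2}\log\left(1+(\Delta_hf)^2\right)dh\,dx.
\end{equation}

\subsection{Statement of the results for \eqref{deep}}
Our main result is the following.

\begin{teo}\label{teo1}
Let $f_0\in L^\infty(\RR)$ and $\epsilon_n\to0^+$. Let $f_0^n\in C_c^\infty(\RR)$ converge to $f_0$ in $L^1_{loc}$, with $\|f^n_0\|_{L^\infty}\le\|f_0\|_{L^\infty}$. Then the solutions $f^n$ of \eqref{viscous} with $\epsilon=\epsilon_n$ and data $f_0^n$ are global. A subsequence converges strongly in $L^1_{loc}(\RR\times[0,\infty))$ to a global weak solution of \eqref{deep} with datum $f_0$.
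\end{teo}

We call $f$ a \emph{limit solution} if it arises in this way with $f_0^n$ a standard mollification of $f_0\one_{[-n,n]}$.

\begin{prop}\label{prop1}
Every limit solution has the following properties.
\begin{itemize}
\item $\|f(t)\|_{L^p}\le\|f_0\|_{L^p}$ for $1\le p\le\infty$ and $t\ge0$.
\item If $f_0\in L^2$, then for all $t\ge0$
\begin{equation}\label{energy}
\|f(t)\|_{L^2}^2+2\int_0^tD(f(\tau))\,d\tau\le\|f_0\|_{L^2}^2.
\end{equation}
\item The density \eqref{density} and $u=(-\partial_y\psi_f,\pax\psi_f)$ satisfy \eqref{darcy} and
$$
\pat\rho+\nabla\cdot(\rho u)=\partial_ym
$$
for a measure $m\ge0$. If $\pax f\in L^1_{loc}(U)$ for an open set $U\subset\RR\times(0,\infty)$, then $m=0$ on $\{(x,t)\in U\}$.
\end{itemize}
\end{prop}

\begin{remark}
A solution of \eqref{deep} is a graph, so it does not follow the overturned curves of \cite{ccfgl}. The measure $m$ moves heavy fluid downwards where an overhang would form. It plays the role of the collapse step in \cite{br} and of the kinetic measure in \cite{lpt}.
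\end{remark}

These solutions extend the classical ones of \cite{cg}, whatever their slope.

\begin{teo}\label{teo2}
Let $g\in C([0,T],H^3)\cap C^1([0,T],L^2)$ solve \eqref{deep}. Let $f$ be any weak solution with $f_0\in L^2\cap L^\infty$ that satisfies \eqref{energy}. Then
$$
\|f(t)-g(t)\|_{L^2}\le e^{Ct}\|f_0-g(0)\|_{L^2},\qquad0\le t\le T,
$$
where $C$ depends only on $\sup_t\|g(t)\|_{W^{2,\infty}}$.
\end{teo}

The slope can be unbounded only during a time proportional to the amplitude.

\begin{teo}\label{teo3}
Every limit solution satisfies
$$
\|\pax f(t)\|_{L^\infty}\le\frac{10^4\|f_0\|_{L^\infty}}{t}\qquad\text{for }t>10^9\|f_0\|_{L^\infty}.
$$
In particular $m=0$ for these times.
\end{teo}

The constants are not optimized. The closest earlier result is due to Cameron \cite{cam2}. It concerns periodic classical solutions in three dimensions, it assumes a Lipschitz bound up to the flattening time, and that time depends on the bound.

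\subsection{Statement of the results for \eqref{confined}}
Equation \eqref{confined} also has the form $\pat f=\pax\Psi[f]$, with the stream function \eqref{psic} below. We use Definition \ref{def} with this flux. The next result includes the large amplitude regime.

\begin{teo}\label{teo4}
Let $\|f_0\|_{L^\infty}\le\pi/2$. Then Theorem \ref{teo1} holds for \eqref{confined}, provided that the approximate data are chosen with $\|f_0^n\|_{L^\infty}<\pi/2$. In particular \eqref{confined} has a global weak solution with $\|f(t)\|_{L^\infty}\le\|f_0\|_{L^\infty}$.
\end{teo}

We do not prove uniqueness after the classical solution has ceased to exist. The compactness argument uses that $x$ is one-dimensional, so it does not cover the three-dimensional problem.

\subsection{Plan of the paper}
Section \ref{sec2} contains the estimates for the stream function, the solution of \eqref{viscous} and its entropy balances. In Section \ref{sec3} we establish \eqref{key} and deduce Theorem \ref{teo1} and Proposition \ref{prop1}. Theorems \ref{teo2}, \ref{teo3} and \ref{teo4} are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}. The Appendix contains a chain rule and two classical lemmas.

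\section{Entropy balances for the approximate problem}\label{sec2}

\subsection{The stream function}

\begin{lem}\label{lempsi}
Let $\|f\|_{L^\infty}\le M$. The following hold on $\RR\times[-M,M]$, with constants depending only on $M$.
\begin{enumerate}
\item[(a)] $|\psi_f(0,0)|\le C$, and for $|x-x'|\le1$
$$|\psi_f(x,y)-\psi_f(x',y')|\le C(|x-x'|+|y-y'|)^{1/2}.$$
\item[(b)] For $|y|<M$ we have $\pax\psi_f=\sgn(y-f(x))+v_f(x,y)$ in the sense of distributions in $x$, and $\int_{x_0}^{x_0+1}|v_f(x,y)|dx\le C$ for all $x_0$.
\item[(c)] $\left|\pax\int\psi_f(x,y)\chi_I'(y)dy\right|\le C_0/|I|$ for every interval $I\subset(-M,M)$.
\item[(d)] Let $\|f_n\|_{L^\infty}\le M$ and let $\eta(f_n)$ converge weakly-$*$ for every continuous $\eta$. Then $\psi_{f_n}$ converges locally uniformly and $v_{f_n}$ converges in $L^1_{loc}$. If $f_n\to f$ a.e., then $\psi_{f_n}\to\psi_f$.
\end{enumerate}
\end{lem}

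\begin{proof}
(a) Translating $f$ translates $\psi_f$ and adds a constant, so we may assume $|x|,|x'|\le1$. The integrand in \eqref{psi} is then bounded by $C(1+z^2)^{-1}$. For $x\neq z$ its gradient in $(x,y)$ is bounded by $C|x-z|^{-1}(1+|z|)^{-1}$. Put $r=|x-x'|+|y-y'|$. Using the first bound where $|x-z|\le2r$ and the second elsewhere, we bound the increment by $Cr\log(2+1/r)$.

(b) For fixed $d$,
$$
\frac1\pi\partial_h\arctan\frac dh=\sgn(d)\delta_0(h)+K(h,d),\qquad K(h,d)=-\frac{d}{\pi(h^2+d^2)}.
$$
Hence $v_f(x,y)=\int K(x-z,y-f(z))dz$. The estimate follows from $\int|K(h,d)|dh\le1$ and $|K|\le Ch^{-2}$.

(c) The sign term contributes at most $\|\chi_I'\|_{L^1}=C/|I|$. The Fourier transform of $K(h,\cdot)$ has modulus $e^{-|h\xi|}$. So $v_f$ contributes at most
$$
\frac1{2\pi}\iint e^{-|h\xi|}|\xi||\hat\chi_I(\xi)|\,d\xi\,dh=\frac1\pi\|\hat\chi_I\|_{L^1}=\frac C{|I|}.
$$

(d) By density of tensor products, $\int\Phi(z,f_n(z))dz$ converges for every $\Phi\in L^1(\RR,C[-M,M])$. Thus $\psi_{f_n}$ converges pointwise, and locally uniformly by (a). For any kernel $\tilde K$, Fubini's theorem gives
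$$
\int_{-M}^M\int_{x_0}^{x_0+1}\left|\int\tilde K(x-z,y-f_n(z))dz\right|dx\,dy\le\|\tilde K\|_{L^1(\RR\times(-2M,2M))}.
$$
The kernel $K$ is integrable on this strip, so it suffices to treat continuous compactly supported kernels. For these we have bounded pointwise convergence. The last assertion follows by dominated convergence.
\end{proof}

\subsection{Global solutions of the approximate problem}
Let $f\in H^3$ and $d(h)=f(x+h)-f(x)$. Then $(\pax-\partial_h)\arctan(d/h)=(d-hf'(x))/(h^2+d^2)$. The function $\arctan(d/h)$ is continuous in $h$ and vanishes at infinity. This gives the well-known formula
\begin{equation}\label{pointwise}
N[f](x)=\frac1\pi\PV\int_\RR\frac{d(h)-hf'(x)}{h^2+d(h)^2}\,dh.
\end{equation}

\begin{lem}\label{lemvisc}
For $\epsilon>0$ and $f(0)\in C_c^\infty$, equation \eqref{viscous} has a unique solution $f\in C([0,\infty),H^{7/2})\cap C^1([0,\infty),H^{3/2})$. It satisfies $\|f(t)\|_{L^\infty}\le\|f(0)\|_{L^\infty}$.
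\end{lem}

\begin{proof}
Write $\bar\Psi[f]=-\mathcal Hf+\frac1\pi\int A(\Delta_hf)dh$ with $A(r)=\arctan r-r$. Since $A(0)=A'(0)=0$, the composition estimates in \cite[Section 2.8]{bcd} give
\begin{multline*}
\|A(g_1)-A(g_2)\|_{H^3}\le C\max_i\|g_i\|_{L^\infty}\|g_1-g_2\|_{H^3}\\
+C\max_i\|g_i\|_{H^3}\|g_1-g_2\|_{L^\infty},
\end{multline*}
with $C$ depending on a bound for $\|g_i\|_{L^\infty}$. We also have
$$
\|\Delta_hf\|_{H^3}\le C|h|^{-1/2}\|f\|_{H^{7/2}},\qquad\|\Delta_hf\|_{L^\infty}\le C(1+|h|)^{-1}\|f\|_{W^{1,\infty}}.
$$
Hence $\bar\Psi:H^{7/2}\to H^3$ is Lipschitz on bounded sets, and
$$\|\bar\Psi[f]\|_{H^3}\le C(\|f\|_{W^{1,\infty}})\|f\|_{H^{7/2}}.$$
On bounded time intervals $\|\pax e^{\epsilon t\pax^2}\|_{H^3\to H^{7/2}}\le C_\epsilon t^{-3/4}$. Duhamel's formula and a contraction argument give a unique local solution. By Gronwall's inequality it continues while $\|f\|_{W^{1,\infty}}$ stays bounded.

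By \eqref{pointwise}, $\pat f\le0$ at a global maximum and $\pat f\ge0$ at a global minimum. This gives the $L^\infty$ bound. By Lemma \ref{lempsi}(a),
$$
|\Psi[f](x)-\Psi[f](x-h)|\le C(1+\|\pax f\|_{L^\infty})^{1/2}(|h|^{1/2}+|h|).
$$
The second derivative of the heat kernel has mean zero. So, for $t\le T$,
$$
\|\pax f(t)\|_{L^\infty}\le\|\pax f(0)\|_{L^\infty}+C_{\epsilon,T}\int_0^t\frac{(1+\|\pax f(\tau)\|_{L^\infty})^{1/2}}{(t-\tau)^{3/4}}d\tau.
$$
This sublinear inequality bounds the slope on $[0,T]$.
\end{proof}

\subsection{The entropy balances}
Let $f$ be as in Lemma \ref{lemvisc} with $|f|\le M$. For $\eta\in C^2$ and $k_0\in[-M,M]$ define
$$
q=-\eta'(f)\psi_f(x,f)+\int_{k_0}^f\eta''(k)\psi_f(x,k)dk.
$$
Multiplying \eqref{viscous} by $\eta'(f)$ we obtain
\begin{equation}\label{entropy}
\pat\eta(f)+\pax q=\int_{k_0}^f\eta''(k)\pax\psi_f(x,k)dk+\epsilon\pax^2\eta(f)-\epsilon\eta''(f)(\pax f)^2.
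\end{equation}
To differentiate the integral in $q$, one mollifies $\psi_f$ in $x$ and passes to the limit with Lemma \ref{lempsi}(a),(b).

The nonlocal term can be symmetrized, as in \cite{gno}. For $k>0$ the set $E=\{f>k\}$ is bounded. Since $\int K(h,d)dh=-\sgn d$,
\begin{multline}\label{symm}
\int_E\pax\psi_f(x,k)dx\\
=-\int_E\int_{E^c}\big(|K(x-z,f(x)-k)|+|K(x-z,k-f(z))|\big)dz\,dx\le0.
\end{multline}
Integrate \eqref{entropy} over $\RR$, with $k_0=0$ and with convex $\eta$ that vanish near $(-\infty,0]$ and approximate $(\cdot-k)_+$. We find that $\int(f-k)_+dx$ does not increase. The same holds for $-f$, which also solves \eqref{viscous}. Integrating against $k^{p-2}dk$, or letting $k\to0$ if $p=1$, we get
\begin{equation}\label{Lp}
\|f(t)\|_{L^p}\le\|f(0)\|_{L^p},\qquad1\le p<\infty.
\end{equation}

\section{Compactness and global weak solutions}\label{sec3}

The next proof uses only Lemmas \ref{lempsi} and \ref{lemvisc}, the balance \eqref{entropy} and the Appendix.

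\begin{proof}[Proof of Theorem \ref{teo1}]
Fix $M>0$ with $M\ge\|f_0\|_{L^\infty}$. Write $\psi^n=\psi_{f^n(t)}$ and $v^n=v_{f^n(t)}$. We pass to subsequences without relabeling, and we often omit the variables $(x,t)$.

\textbf{Step 1: The Young measure.} By Lemma \ref{lempsi}, the flux $q$ in \eqref{entropy} is locally bounded and the first term on the right is bounded in $L^1_{loc}$, uniformly in $n$. Taking $\eta(y)=y^2$ we see that $\epsilon_n(\pax f^n)^2$ is bounded in $L^1_{loc}(\RR\times[0,\infty))$. This has two consequences for every $\eta\in C^2$.

First, $\epsilon_n\pax^2\eta(f^n)\to0$ in $H^{-1}_{loc}$. So Lemma \ref{lemdc} applies to any two of our entropy pairs.

Second, for $\zeta\in C_c^\infty(\RR)$ the functions $t\mapsto\int\zeta\eta(f^n)dx$ are bounded in $W^{1,1}(0,T)$. By Helly's theorem and a diagonal argument, $f^n(t)$ satisfies the hypothesis of Lemma \ref{lempsi}(d) for every $t$. Hence $\psi^n(t)\to\psi(t)$ locally uniformly for every $t$. By dominated convergence, $v^n\to v$ in $L^1_{loc}$ in the variables $(x,y,t)$. The limit $\psi$ inherits (a) and (c).

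Let $\nu_{x,t}$ be the Young measure of $f^n$, and let $\langle\cdot\rangle$ denote integration against $\nu_{x,t}(d\lambda)$. For $|k|<M$ define
\begin{align*}
\alpha_k&=\langle(\lambda-k)_+\rangle,&F_k&=-\langle\one_{\{\lambda>k\}}(\psi(\lambda)-\psi(k))\rangle,\\
\beta_k&=\langle(k-\lambda)_+\rangle,&G_k&=\langle\one_{\{\lambda<k\}}(\psi(\lambda)-\psi(k))\rangle.
\end{align*}
These are continuous in $k$. The function $s(k)=\nu((k,\infty))$ is the weak-$*$ limit of $\one_{\{f^n>k\}}$ in the variables $(x,k,t)$. Therefore $w:=\pax\psi=1-2s+v\in L^1_{loc}$. Since $v^n$ converges strongly,
\begin{equation}\label{sign}
\begin{aligned}
\one_{\{f^n>k\}}\pax\psi^n&\rightharpoonup s(v-1)=sw-2s(1-s),\\
-\one_{\{f^n<k\}}\pax\psi^n&\rightharpoonup-(1-s)(v+1)=-(1-s)w-2s(1-s).
\end{aligned}
\end{equation}
The term $s(1-s)$ is the one in Otto's relaxation \cite{otto}. Its sign is favorable because the heavier fluid lies below.

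For $\theta\in C_c(-M,M)$ we use the entropies
$$
\eta^+_\theta(y)=\int\theta(k)(y-k)_+dk,\qquad\eta^-_\theta(y)=\int\theta(k)(k-y)_+dk,
$$
with $k_0=-M$ and $k_0=M$ respectively. The corresponding pairs $(\eta,q)$ converge weakly to $\int\theta(k)(\alpha_k,F_k)dk$ and $\int\theta(k)(\beta_k,G_k)dk$. For $t<0$ we set $\nu=\delta_{f_0(x)}$ and $\psi=w=0$. We pass to the limit in \eqref{entropy} with $\theta\ge0$, using the strong convergence of the data. Since countably many test functions suffice, for a.e. $k$ we get
\begin{equation}\label{ineq}
\pat\alpha_k+\pax F_k\le s(k)w(k),\qquad\pat\beta_k+\pax G_k\le-(1-s(k))w(k)
\end{equation}
in $\mathcal D'(\RR^2)$.

Let $[Y_-,Y_+]$ be the convex hull of the support of $\nu_{x,t}$. Put $J=(Y_-,Y_+)$ and $\ell=Y_+-Y_-$. We have to show that $\ell=0$ a.e.

\textbf{Step 2: The horizontal velocity is constant on $J$.} This step is Tartar's argument \cite{tartar}. Suppose that the support of $\theta_2$ lies to the left of the support of $\theta_1$. At each point, one of the two pairs associated with $\eta^+_{\theta_1}(f^n)$ and $\eta^-_{\theta_2}(f^n)$ vanishes. We apply Lemma \ref{lemdc} to countably many such $\theta_1,\theta_2$ and use continuity in $k$. For a.e. $(x,t)$ we obtain
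\begin{equation}\label{parallel}
\alpha_bG_a=\beta_aF_b\qquad\text{for all }-M<a\le b<M.
\end{equation}
On $J$ both $\alpha_k$ and $\beta_k$ are positive. So there is a number $c=c(x,t)$ with
\begin{equation}\label{common}
F_k=c\alpha_k,\qquad G_k=c\beta_k\qquad\text{for all }k\in J.
\end{equation}
We set $c=0$ where $\ell=0$.

Let $\phi(y)=\psi(y)+cy$. Then $\langle\one_{\{\lambda>k\}}(\phi(\lambda)-\phi(k))\rangle=0$ for $k\in J$. Subtracting these identities at $k<k'$ gives
$$
s(k')|\phi(k')-\phi(k)|\le\nu((k,k'])\operatorname*{osc}_{[k,k']}\phi.
$$
On a compact subinterval of $J$, the function $s$ is bounded below and $\phi$ is uniformly continuous. Summing over finer and finer partitions shows that $\phi$ is constant. So $\psi$ is affine on $J$ with slope $-c$, and (a) gives
\begin{equation}\label{fluxbound}
|c|\ell\le C\ell^{1/2}.
\end{equation}

\textbf{Step 3: The vertical velocity is affine on $J$.} Let $I\subset(-M,M)$ be an open interval and $\theta\in C_c^\infty(I)$. For a.e. $t$ the function $x\mapsto\int\psi\theta''dy$ is locally absolutely continuous. By Step 2 it vanishes a.e. on the set $\{I\subset J\}$. Hence its derivative $\int w\theta''dy$ also vanishes a.e. there. Using countably many $I$ and $\theta$, we find that for a.e. $(x,t)$ the function $w$ agrees a.e. on $J$ with an affine function. We call its slope $-\kappa(x,t)$, and set $\kappa=0$ where $\ell=0$.

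Define $c_I=\int\psi\chi_I'dy$. It is locally bounded, and $|\pax c_I|\le C_0/|I|$ by (c). Moreover
\begin{equation}\label{cI}
c_I=c,\qquad\pax c_I=\int w\chi_I'dy=\kappa\qquad\text{a.e. on }\{I\subset J\}.
\end{equation}
Exhausting $J$ by rational intervals, we get
\begin{equation}\label{kappa}
|\kappa|\ell\le C_0\quad\text{a.e.}
\end{equation}

\textbf{Step 4: Localization to the mixing zone.} Fix $\delta\in(0,2M)$. For $a\in(-M,M-\delta)$ let $b=a+\delta$, $I=(a,b)$ and
$$
H_a=\frac{\alpha_b\beta_a}{\alpha_b+\beta_a},\qquad X_a=\frac{H_a^2}{\alpha_b^2}s(b),\qquad Z_a=\frac{H_a^2}{\beta_a^2}(1-s(a)).
$$
We define all three to be zero where $\alpha_b\beta_a=0$. Note that $H_a>0$ exactly when $Y_-<a<Y_+-\delta$.

Where $\alpha_b=0$ we have $F_b=s(b)=0$. Each $\nu_{x,t}$ has at most countably many atoms. So, for a.e. $a$, we also have $G_a=1-s(a)=0$ a.e. where $\beta_a=0$. By \eqref{ineq} and \eqref{parallel}, Lemma \ref{lemchain} applies to $(\alpha_b,F_b)$ and $(\beta_a,G_a)$ for a.e. $a$. With \eqref{common} and \eqref{cI} it gives
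$$
\pat H_a+\pax(c_IH_a)\le X_aw(b)-Z_aw(a).
$$
The velocity $c_I$ is Lipschitz in $x$. We can therefore apply Lemma \ref{lemdl} with $\Theta_j(r)=jr/(1+jr)$. Using \eqref{cI} again,
\begin{multline}\label{renorm}
\pat\Theta_j(H_a)+\pax(c\,\Theta_j(H_a))\le\Theta_j'(H_a)\big(X_aw(b)-Z_aw(a)\big)\\
+\kappa\big(\Theta_j(H_a)-H_a\Theta_j'(H_a)\big).
\end{multline}

\textbf{Step 5: Proof of \eqref{key}.} We integrate \eqref{renorm} in $a$. By Fubini's theorem the right-hand side can be computed at a fixed $(x,t)$, and it vanishes unless $\ell>\delta$. In that case $a\mapsto H_a$ is Lipschitz on $[Y_-,Y_+-\delta]$ and vanishes at both endpoints. Its derivative is $Z_a-X_a$. By Step 3, $w(b)=w(a)-\kappa\delta$ a.e. on this interval. Thus
$$
X_aw(b)-Z_aw(a)=-w(a)\partial_aH_a-\kappa\delta X_a.
$$
Integrating by parts,
$$
-\int w(a)\,\partial_a\Theta_j(H_a)\,da=-\kappa\int\Theta_j(H_a)\,da.
$$
This cancels the term $\kappa\Theta_j(H_a)$ in \eqref{renorm}.

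Next, $r^2\Theta_j'(r)$ is increasing and $H_a\le\alpha_b$. Hence
$$
0\le\int\Theta_j'(H_a)X_a\,da\le\int\Theta_j'(\alpha_b)s(b)\,da=-\int\partial_a\Theta_j(\alpha_{a+\delta})\,da\le1.
$$
So $\ell_{j,\delta}=\int\Theta_j(H_a)da$ satisfies
$$
\pat\ell_{j,\delta}+\pax(c\,\ell_{j,\delta})\le|\kappa|\int H_a\Theta_j'(H_a)\,da+|\kappa|\delta\one_{\{\ell>\delta\}}.
$$
By \eqref{kappa}, each term on the right is at most $C_0$. The first tends to zero pointwise as $j\to\infty$, and the second as $\delta\to0$. Also $0\le\ell_{j,\delta}\le\ell$, and $\ell_{j,\delta}\to(\ell-\delta)_+$ as $j\to\infty$. We let $j\to\infty$ and then $\delta\to0$. By \eqref{fluxbound} and dominated convergence, \eqref{key} holds in $\mathcal D'(\RR^2)$.

\textbf{Step 6: Conclusion.} Recall that $\ell=0$ for $t<0$. We test \eqref{key} with a cutoff at scale $R$ and use \eqref{fluxbound}. For a.e. $t<T$ and all integers $R\geq1$,
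$$
\int_{-R}^R\ell(x,t)dx\le\frac CR\int_0^T\int_{-2R}^{2R}\ell^{1/2}dx\,d\tau.
$$
Since $\ell\le2M$, the right-hand side is bounded in $R$. Hence $\ell\in L^\infty((0,T),L^1(\RR))$. By the Cauchy--Schwarz inequality the right-hand side is then $O(R^{-1/2})$, so $\ell=0$ a.e.

Thus $\nu=\delta_f$ for some $f$, and $f^n\to f$ in $L^1_{loc}$ and a.e. By Lemma \ref{lempsi}(a),(d), $\Psi[f^n]\to\Psi[f]$ a.e. and locally boundedly. So we can pass to the limit in the weak form of \eqref{viscous}. For $\zeta\in C_c^\infty$ the functions $t\mapsto\int\zeta f^ndx$ are uniformly Lipschitz. Hence $f^n(t)\rightharpoonup f(t)$ weakly-$*$ for every $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
The approximate data satisfy $\|f_0^n\|_{L^p}\le\|f_0\|_{L^p}$. The first two statements follow from Lemma \ref{lemvisc}, \eqref{Lp} and \eqref{D}, by weak lower semicontinuity and Fatou's lemma.

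Differentiating \eqref{psi} shows that $\psi_f$ is locally absolutely continuous in $y$ and that $u\in L^1_{loc}$. It also gives $u=-\nabla\Pi+(0,\sgn(y-f))$, where
$$
\Pi=\frac1\pi\int_\RR\Big[\log|(x-z,y-f(z))|-\Big(\log|z|-\frac xz\Big)\one_{\{|z|>1\}}\Big]dz.
$$
This is \eqref{darcy}. Now $s=\one_{\{y<f\}}$, $\alpha_y=\int_y^\infty s$ and $F_y=\int_y^\infty su_1$. Since $M$ can be taken arbitrarily large, \eqref{ineq} shows that
$$m=2(su_2-\pat\alpha_y-\pax F_y)$$
is a nonnegative distribution in $(x,y,t)$. Differentiating in $y$ gives the equation for $\rho$.

Suppose that $\pax f\in L^1_{loc}(U)$. We mollify \eqref{deep}, multiply by $\eta'$ of the mollified function and pass to the limit. In $U$ we get
$$
\pat\eta(f)=\pax(\eta'(f)\Psi[f])-\eta''(f)\pax f\,\Psi[f].
$$
As before, this yields \eqref{entropy} with $\epsilon=0$. Taking $\eta=\eta_\theta^+$ shows that $m=0$ over $U$.
\end{proof}

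\section{Weak-strong uniqueness}\label{sec4}

We use the relative entropy method (see \cite{daf}).

\begin{proof}[Proof of Theorem \ref{teo2}]
\textbf{Step 1:} Let $\Psi_R[f]=\frac1\pi\int_{|h|<R}\arctan(\Delta_hf)dh$. Since $\arctan^2r\le C\log(1+r^2)$, we have $\|\Psi_1[f]\|^2_{L^2}\le CD(f)$. The difference $\Psi_R-\Psi_1$ consists of a truncated Hilbert transform and the integral of $A(\Delta_hf)$, and
$$\|A(\Delta_hf)\|_{L^2}\le C|h|^{-3}\|f\|_{L^\infty}^2\|f\|_{L^2}.$$
By \eqref{energy}, $\Psi_R[f]\to\bar\Psi[f]$ in $L^2(\RR)$ for a.e. $t$, and $\bar\Psi[f]\in L^2(\RR\times(0,T))$. In the same way $\pax\Psi_R[g]\to N[g]$ in $L^2$.

By density we may now use $g$ as a test function. Put $\phi=f-g$, so that $\|\phi\|_{L^2}^2=\|f\|_{L^2}^2-\|g\|_{L^2}^2-2\int g\phi$. Using \eqref{energy} for $f$ and \eqref{D} for $g$, we obtain
\begin{gather*}
\|\phi(t)\|_{L^2}^2\le\|\phi(0)\|_{L^2}^2+2\int_0^t\mathcal R\,d\tau,\\
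\mathcal R=D(g)-D(f)+\int g'(\bar\Psi[f]-\bar\Psi[g])dx-\int\phi N[g]dx.
\end{gather*}

\textbf{Step 2:} Consider the symmetric functions of $(x,z)$
$$
a=\frac{g(x)-g(z)}{x-z},\qquad e=\frac{\phi(x)-\phi(z)}{x-z},\qquad b=\frac{g'(x)+g'(z)}2-a.
$$
After symmetrization, the first three terms of $\pi\mathcal R$ add up to
$$
\lim_{R\to\infty}\iint_{|x-z|<R}\int_0^e\frac{b-r}{1+(a+r)^2}\,dr\,dz\,dx.
$$
For the last term we use $2b/(x-z)=(\pax-\partial_z)a$, which gives
$$
\iint_{|x-z|<R}\frac{be}{1+a^2}\,dz\,dx=\int\phi(x)\Big(\pi\pax\Psi_R[g]-2\big[\arctan a\big]_{z=x-R}^{z=x+R}\Big)dx.
$$
The boundary term is $O(1/R)$ in $L^2$, so this tends to $\pi\int\phi N[g]$. Therefore $\pi\mathcal R=\lim_R\iint_{|x-z|<R}W$, where
$$
W=-\int_0^e\frac{r\,dr}{1+(a+r)^2}+b\int_0^e\left(\frac1{1+(a+r)^2}-\frac1{1+a^2}\right)dr.
$$

\textbf{Step 3:} Let $L=1+\sup_t\|g\|_{W^{2,\infty}}$. Then $|a|\le L$ and $|b|\le L\min(2,|x-z|)$. For some $c_1=c_1(L)>0$,
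$$
W\le-c_1\min(e^2,1)+|b|\min(e^2,|e|).
$$
If $|x-z|>c_1/L$, we use $W\le2Le^2$. If $|x-z|\le c_1/L$ and $|e|\le1$, then $W\le0$. In the remaining case
$$
W\le-c_1+L|\phi(x)-\phi(z)|\le\frac{L^2}{4c_1}|\phi(x)-\phi(z)|^2.
$$
Integrating, $\mathcal R\le C(L)\|\phi\|_{L^2}^2$. Gronwall's inequality finishes the proof.
\end{proof}

\section{Large time dynamics}\label{sec5}

Following \cite{kis,cam2}, we use a time-dependent modulus that is positive at the origin. We take it smooth and convex. This controls the short-range part of \eqref{pointwise} with no bound on the slope.

\begin{proof}[Proof of Theorem \ref{teo3}]
We may assume $M=\|f_0\|_{L^\infty}>0$. Let $T>10^9M$ and write $f=f^n$. For $0\le t<T$ define
$$
\omega(\xi,t)=\delta+a\sqrt{\delta^2+\xi^2},\quad\delta=2M\Big(1-\frac tT\Big)^2,\quad a=\frac{5000M}T\Big(1+\frac tT\Big).
$$
Note that $a\le10^{-5}$. We claim that $f(x,t)-f(x',t)<\omega(x-x',t)$ for all $x,x'$ and $t<T$. The theorem follows on letting $t\to T$ and then $n\to\infty$.

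\textbf{Step 1: The first contact.} The claim holds at $t=0$. The function $f$ vanishes at infinity, locally uniformly in time, and $\omega\ge\max(\delta,a|\xi|)$. So if the claim fails, there is a first time $t\in(0,T)$ at which equality holds for some pair $x,x'$. We work at this time and set
\begin{gather*}
\xi=x-x',\qquad r=\sqrt{\delta^2+\xi^2},\qquad\sigma=\omega'(\xi),\\
d_1(h)=f(x+h)-f(x),\qquad d_2(h)=f(x'+h)-f(x').
\end{gather*}
Then $f'(x)=f'(x')=\sigma$, $|\sigma|\le a$, $|d_i(h)|\le\omega(h)$ and $d_1\le d_2$. In particular $f''(x)\le f''(x')$. By \eqref{pointwise},
\begin{equation}\label{contact}
\pat\omega(\xi)\le\frac1\pi\int_\RR\big(\Gamma(h,d_1)-\Gamma(h,d_2)\big)dh,\qquad\Gamma(h,d)=\frac{d-\sigma h}{h^2+d^2}.
\end{equation}

\textbf{Step 2: The range $|h|\le8\delta$.} If $|\zeta-\xi|\le8\delta$, then $\omega''(\zeta)\le a(\delta^2+\zeta^2)^{-1/2}\le9a/r$. Hence
\begin{gather*}
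d_1\le\omega(\xi+h)-\omega(\xi)\le\sigma h+\frac{9a}{2r}h^2,\\
d_2\ge\omega(\xi)-\omega(\xi-h)\ge\sigma h-\frac{9a}{2r}h^2.
\end{gather*}
So this range contributes at most $144a\delta/r$ to the integral in \eqref{contact}.

\textbf{Step 3: The range $|h|\ge8\delta$.} Here $|d_i|\le\omega(h)\le|h|/4$. For $|d|\le|h|/4$,
$$
\partial_d\Gamma=\frac{h^2-d^2+2\sigma hd}{(h^2+d^2)^2}\ge\frac1{2h^2}.
$$
So the integrand is at most $-(d_2-d_1)/(2h^2)\le0$. We keep only $L\le h\le2L$, where $L=8r$. We have
\begin{align*}
\int_L^{2L}(d_2-d_1)dh&=L\omega(\xi)-\int_0^\xi\big(f(x'+2L+\zeta)-f(x'+L+\zeta)\big)d\zeta\\
&\ge L\omega(\xi)-|\xi|\omega(L)\ge\delta(L-|\xi|)\ge\tfrac78\delta L.
\end{align*}
This range therefore contributes at most $-7\delta/(512r)$.

\textbf{Step 4: Conclusion.} Since $a\le10^{-5}$, the right-hand side of \eqref{contact} is at most $-\delta/(512r)$. The left-hand side is at least $2\delta'+a'r$. Thus
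$$
2|\delta'|\ge a'r+\frac\delta{512r}\ge2\sqrt{\frac{a'\delta}{512}}.
$$
As $(\delta')^2=8M\delta/T^2$, this gives $a'\le4096M/T^2$. But $a'=5000M/T^2$, a contradiction.
\end{proof}

\section{The confined problem}\label{sec6}

Let
$$
E(h,d)=\sgn(h)\sum_{j\ge1}\frac{e^{-j|h|}}j\sin(jd)=-\sgn(h)\operatorname{Im}\log\big(1-e^{-|h|+id}\big).
$$
For $|f|\le\pi/2$ the stream function in the strip is
\begin{equation}\label{psic}
\psi_f(x,y)=\frac1\pi\int_\RR\big[E(x-z,y-f(z))+E(x-z,y+f(z)-\pi)\big]dz.
\end{equation}
It vanishes at $y=\pm\pi/2$. For $h\neq0$,
$$
2\partial_dE=\frac{\sinh h}{\cosh h-\cos d}-\sgn h.
$$
Hence, for smooth $f$ with $\|f\|_{L^\infty}<\pi/2$, the right-hand side of \eqref{confined} is $\pax\Psi[f]$, where $\Psi[f](x)=\psi_f(x,f(x))$.

\begin{proof}[Proof of Theorem \ref{teo4}]
It suffices to prove Lemma \ref{lempsi} with $M=\pi/2$, and Lemma \ref{lemvisc} for $\|f(0)\|_{L^\infty}<\pi/2$. Then \eqref{entropy} and the proof of Theorem \ref{teo1} apply without change.

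\textbf{Step 1: The stream function.} We have $|E|\le Ce^{-|h|}$ and $|\nabla E|\le C/(e^{|h|}-1)$ for $h\ne0$. This gives (a) as before. For $|d|<2\pi$ the jump of $E$ at $h=0$ is $\pi\sgn d-d$. So the formula in (b) holds with
\begin{gather*}
v_f=-\frac{2y}\pi+\int_\RR\big[K(x-z,y-f(z))+K(x-z,y+f(z)-\pi)\big]dz,\\
K(h,d)=-\frac1\pi\sum_{j\ge1}e^{-j|h|}\sin(jd)=-\frac{\sin d}{2\pi(\cosh h-\cos d)}.
\end{gather*}
Again $\int|K|dh\le1$ and $|K|\le Ch^{-2}$, so (b) and (d) follow as before. In (c), the Fourier integral is replaced by $C\sum_{j\ge1}|\hat\chi(j|I|)|\le C/|I|$, and the term $2y/\pi$ contributes $2/\pi\le2/|I|$.

\textbf{Step 2: Local solutions.} Put $E_1(h,d)=E(h,d)-\one_{\{|h|<1\}}\arctan(d/h)$ and $E_2(h,d)=E(h,d-\pi)$. Then
\begin{multline*}
\pi\Psi[f]=\int_{|h|<1}\arctan(\Delta_hf)dh\\
+\int_\RR\big[E_1(h,f(x)-f(x-h))+E_2(h,f(x)+f(x-h))\big]dh.
\end{multline*}
The function $\log((1-e^{-\zeta})/\zeta)$ is holomorphic for $|\operatorname{Im}\zeta|<2\pi$. So $E_1$ and $E_2$ are smooth in $d\in(-\pi,\pi)$, and all their $d$-derivatives are $O(e^{-|h|})$, locally uniformly in $d$. Both vanish at $d=0$. The $H^3$ estimates in Lemma \ref{lemvisc} therefore hold for $\Psi$, with constants depending also on $\pi/2-\|f\|_{L^\infty}$. This gives a local solution.

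\textbf{Step 3: The maximum principle} (compare \cite{cgo}). Let $f'(x)=0$ and $y=f(x)$. The function
$$e(h)=E(h,y-f(x-h))+E(h,y+f(x-h)-\pi)$$
vanishes at infinity, and $e(0^\pm)=\mp y$. Integrating $e'$ over $h\neq0$ gives $N[f](x)=v_f(x,y)$. Write $B=\cosh h$, $Y=\sin y$ and $Z=\sin f(x-h)$. Using $\int\sin(2y)(B+\cos2y)^{-1}dh=4y$ and adding the fractions, we find
$$
N[f](x)=-\frac{\cos y}\pi\int_\RR\frac{(Y-Z)(B^2+B-Y^2-YZ)}{(B+\cos2y)(B^2-2BYZ+Y^2+Z^2-1)}\,dh.
$$
The last factor in the denominator equals
$$\big(B-\cos(y-f(x-h))\big)\big(B+\cos(y+f(x-h))\big).$$
So for $h\ne0$ every factor in the integrand except $Y-Z$ is positive. Hence $N[f]\le0$ at a global maximum and $N[f]\ge0$ at a global minimum. It follows that $\|f(t)\|_{L^\infty}\le\|f(0)\|_{L^\infty}<\pi/2$. The slope is bounded as in Lemma \ref{lemvisc}, and the solution is global.
\end{proof}

\appendix
\section{Auxiliary results}

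The first lemma is a chain rule for two densities carried by a common velocity with no regularity. For exact solutions and bounded velocities, renormalization in one dimension is due to Panov \cite{panov}. Chain rules for fields with measure divergence are obtained by Lagrangian methods in \cite{bb,abrv}. We give a direct proof of the version for inequalities that we need.

\begin{lem}\label{lemchain}
Let $\alpha,\beta,F,G\in L^\infty_{loc}(\RR^2)$ and $S_1,S_2\in L^1_{loc}(\RR^2)$, with $\alpha,\beta\ge0$ and $\alpha G=\beta F$ a.e. Put $\sigma=\alpha+\beta$, and assume that $F,G,S_1,S_2$ vanish a.e. on $\{\sigma=0\}$. If
$$
\pat\alpha+\pax F\le S_1,\qquad\pat\beta+\pax G\le S_2,
$$
then
$$
\pat\frac{\alpha\beta}\sigma+\pax\frac{\beta^2F+\alpha^2G}{\sigma^2}\le\frac{\beta^2S_1+\alpha^2S_2}{\sigma^2},
$$
where the quotients are zero on $\{\sigma=0\}$.
\end{lem}

\begin{proof}
It is enough to prove that
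\begin{equation}\label{integrated}
\iint\frac{\beta^2S_1+\alpha^2S_2}{\sigma^2}\,dx\,dt\ge0
\end{equation}
when all six functions have compact support. Indeed, given a test function $\varphi\ge0$, we apply \eqref{integrated} to $\varphi\alpha,\varphi\beta,\varphi F,\varphi G$, with sources $\varphi S_1+\alpha\pat\varphi+F\pax\varphi$ and $\varphi S_2+\beta\pat\varphi+G\pax\varphi$. These sources vanish where $\varphi=0$, because $\nabla\varphi=0$ there. The result is the desired inequality tested with $\varphi$.

For $\gamma>0$ define, at each time,
$$
P(x)=\gamma\int_{-\infty}^x\beta(z)e^{-\gamma\int_z^x\sigma}dz,\qquad Q(x)=\gamma\int_x^\infty\beta(z)e^{-\gamma\int_x^z\sigma}dz.
$$
Then $0\le P,Q\le1$, $\pax P=\gamma(\beta-\sigma P)$ and $\pax Q=-\gamma(\beta-\sigma Q)$. Consequently
\begin{equation}\label{PQ}
\pax(PQ)=\gamma\beta(Q-P),\qquad\pax\big((1-P)(1-Q)\big)=-\gamma\alpha(Q-P).
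\end{equation}
Suppose for the moment that the functions are smooth, and do not assume $\alpha G=\beta F$. The function $Q\pat P$ has compact support, and
$$
\pax(Q\pat P)=\gamma\big[-\beta\pat P+Q(1-P)\pat\beta-PQ\pat\alpha\big].
$$
It follows that
$$
\frac d{dt}\int\beta(1-P)dx=\int\big[PQ\pat\alpha+(1-P)(1-Q)\pat\beta\big]dx.
$$
Both weights are nonnegative. We insert the two inequalities, integrate in time and use \eqref{PQ}:
\begin{equation}\label{almost}
0\le\iint\big[PQS_1+(1-P)(1-Q)S_2+\gamma(Q-P)(\beta F-\alpha G)\big]dx\,dt.
\end{equation}

In the general case we apply \eqref{almost} to space-time mollifications, with $\gamma$ fixed. Along a subsequence the mollified $\alpha,\beta$ converge in $L^1(\RR)$ for a.e. $t$. So the corresponding $P,Q$ converge a.e. and boundedly. Thus \eqref{almost} holds for the original functions, and its last term is zero.

Finally let $\gamma\to\infty$. Let $x$ be a Lebesgue point of $\beta(\cdot,t)$ and $\sigma(\cdot,t)$ with $\sigma(x)>0$. The part $x-R/\gamma<z<x$ of the integral defining $P$ tends to $(1-e^{-R\sigma(x)})\beta(x)/\sigma(x)$. The rest has upper limit at most $e^{-R\sigma(x)}$. Since $R$ is arbitrary, $P\to\beta/\sigma$ a.e. on $\{\sigma>0\}$, and the same holds for $Q$. Dominated convergence gives \eqref{integrated}.
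\end{proof}

The second lemma is the DiPerna--Lions renormalization for subsolutions.

\begin{lem}[\cite{dl}]\label{lemdl}
Let $0\le H\in L^\infty(\RR^2)$, $S\in L^1_{loc}$, and $c\in L^\infty_{loc}$ with $\pax c\in L^\infty$. If $\pat H+\pax(cH)\le S$ and $\Theta\in C^1([0,\infty))$ is nondecreasing, then
$$
\pat\Theta(H)+\pax(c\,\Theta(H))\le\Theta'(H)S+\big(\Theta(H)-H\Theta'(H)\big)\pax c.
$$
\end{lem}

\begin{proof}
Let $H^r$ be the mollification of $H$ in $x$. By the commutator lemma \cite[Lemma II.1]{dl}, $\pat H^r\le S^r-\pax(cH^r)$ with $S^r\to S$ in $L^1_{loc}$. The right-hand side is locally integrable. Mollifying in time and using $\Theta'\ge0$, we get $\pat\Theta(H^r)\le\Theta'(H^r)(S^r-\pax(cH^r))$. We apply the chain rule in $x$ and let $r\to0$.
\end{proof}

The last lemma combines Murat's lemma with the div-curl lemma.

\begin{lem}[\cite{murat,tartar}]\label{lemdc}
Let $U\subset\RR^2$ be open and let $(\eta_i^n,q_i^n)\rightharpoonup(\eta_i,q_i)$ weakly-$*$ in $L^\infty_{loc}(U)$ for $i=1,2$. Suppose that each $\pat\eta_i^n+\pax q_i^n$ is the sum of a sequence bounded in $L^1_{loc}(U)$ and a sequence precompact in $H^{-1}_{loc}(U)$. Then $\eta_1^nq_2^n-\eta_2^nq_1^n\to\eta_1q_2-\eta_2q_1$ in $\mathcal D'(U)$.
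\end{lem}

\end{document}
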